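\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{context}[thm]{Context}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\res}{res}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
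\newcommand{\hh}{\mathsf h}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}

\begin{document}
\title{\textbf{Which Hitchin fibrations are Ng\^o fibrations?}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a split reductive group with Coxeter number $\hh$ over a field of characteristic zero or $p>2\hh-2$. Let $\cL$ be a line bundle of degree at least $\max\{2g-2,1\}$ on a curve $C$ of genus $g$. We prove that the Hitchin fibration for $\cL$-valued $G$-Higgs bundles is an Ng\^o fibration, except precisely when $\cL\otimes\omega_C^{-1}$ is torsion with order in an explicit finite list attached to $G$. In particular, the canonical Hitchin fibration of $G$ is $\delta$-regular and decomposes into Ng\^o strings in every characteristic $p>2\hh-2$.
\end{abstract}

\tableofcontents

\section{Introduction}

Ng\^o's proof of the Fundamental Lemma \cite{Ngo} rests on a precise form of the Decomposition Theorem over an open subset of the Hitchin base. De Cataldo, Fringuelli, Fernandez Herrero and Mauri \cite{dCFFM}, following \cite{MS}, singled out the properties that give such a statement over the whole base, and called the resulting structure an Ng\^o fibration. They established these properties for canonical and logarithmic Higgs bundles in characteristic zero. Their construction of the underlying weak Abelian fibration covers many more line bundles and characteristics. Here we determine, throughout that larger range, which Hitchin fibrations are Ng\^o fibrations.

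Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a field $k$. Let $G$ be a split connected reductive group, with maximal torus $T$ and Weyl group $W$. We exclude the trivial case $G=T$, and write $\hh$ for the largest Coxeter number of a simple factor of $G$.

\begin{context}\label{context}
Throughout, the characteristic $p$ of $k$ is zero or larger than $2\hh-2$, and $\cL$ is a line bundle on $C$ with $\deg\cL\geq\max\{2g-2,1\}$.
\end{context}

Fix $d\in\pi_1(G)$. Let $M=M^d_{G,\cL}$ be the moduli space of semistable $\cL$-valued $G$-Higgs bundles of degree $d$. Let $h\colon M\to A$ be the Hitchin fibration, $n$ its relative dimension, and $P^\circ\to A$ its connected group scheme of symmetries. Context \ref{context} is exactly the hypothesis under which \cite[Thm.~D]{dCFFM} shows that $(M,P^\circ,A)$ is a weak Abelian fibration.

For a geometric point $a$ of $A$, let $\delta(a)$ and $\delta^{\rm ab}(a)=n-\delta(a)$ be the dimensions of the affine and Abelian parts of $P^\circ_a$. For irreducible $Z\subseteq A$, let $\delta(Z)$ be the generic value of $\delta$ on $Z$. By \cite[Def.~1.1]{dCFFM}, the triple is an \emph{Ng\^o fibration} if two further conditions hold:
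\begin{itemize}
\item ($\delta$-regularity) $\codim_A Z\geq\delta(Z)$ for every irreducible subvariety $Z\subseteq A$;
\item (cohomological bound) $\tau_{>2n}Rh_*(IC_M[-\dim M])=0$.
\end{itemize}

\subsubsection*{Main result on Hitchin fibrations}

Let $\fa$ be the complex span of the coroots. For a subgroup $\Gamma\subseteq W$ and a character $\chi\colon\Gamma\to\mathbb C^\times$, let $\fa^\chi$ be the corresponding eigenspace.

\begin{defn}[Resonance]
An integer $m\geq2$ is \emph{resonant} for $G$ if there are a subgroup $\Gamma\subseteq W$ and a character $\chi$ of $\Gamma$ of order $m$ with $\fa^\Gamma=0$ and $\fa^\chi\neq0$. The line bundle $\cL$ is \emph{resonant} if $\cL\otimes\omega_C^{-1}$ is torsion of resonant order.
\end{defn}

An integer is resonant for $G$ if and only if it is so for some simple factor. For simple groups the list is as follows (Proposition \ref{prop:table}).
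\[
\begin{array}{l|l}
\text{type}&\text{resonant integers}\\ \hline
A_{j-1}&\text{the divisors $m\geq2$ of $j$}\\
B_j,\ C_j,\ D_j&\text{the even integers $2\leq m\leq\hh$}\\
G_2&2,3,6\\
F_4&2,3,4,6,8,12\\
E_6&2,3,6,9,12\\
E_7&2,3,4,6,8,10,12,14,18\\
E_8&2,3,4,5,6,8,9,10,12,14,15,18,20,24,30
\end{array}
\]

\begin{introthm}[Classification]\label{thmA}
In Context \ref{context}, the following are equivalent:
\begin{enumerate}[(1)]
\item the triple $(M^d_{G,\cL},P^\circ,A)$ is an Ng\^o fibration;
\item the group scheme $P^\circ\to A$ is $\delta$-regular;
\item the line bundle $\cL$ is not resonant.
\end{enumerate}
In particular, they hold when $\cL=\omega_C$ and whenever $\deg\cL>2g-2$. If they hold and $k$ is algebraically closed, then $Rh_*IC_M$ is a direct sum of Ng\^o strings, and each of its supports $Z$ satisfies $\codim_AZ=\delta(Z)$.
\end{introthm}

\begin{proof}
All three conditions can be tested over $\overline k$. By definition, (1) implies (2). Conditions (2) and (3) are equivalent by Theorem \ref{thmC} below. Together they imply (1), by Theorem \ref{thmB} below and \cite[Thm.~D]{dCFFM}. The last assertion is the Decomposition Theorem for Ng\^o fibrations \cite[Prop.~1.2]{dCFFM}.
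\end{proof}

\begin{remark}
The degree bound cannot simply be lowered. If $G$ is semisimple and $g-1<\deg\cL<2g-2$, then $\dim A<n=\delta(0)$, so $\delta$-regularity fails at the origin. We do not claim that the bound on $p$ is optimal. The group $P^\circ$ is defined whenever $p\nmid|W|$, and our proof does not settle $\delta$-regularity for such primes $p\leq2\hh-2$.
\end{remark}

\subsubsection*{Comparison with the known cases}

Property (1) is \cite[Thm.~A]{dCFFM} when $p=0$ and $\cL=\omega_C(D)$ with $D$ reduced and effective. For $\mathrm{GL}_j$ in characteristic zero and $\deg\cL>2g-2$, see \cite{CL,MS}.

In positive characteristic, Ng\^o \cite[\S5.7]{Ngo} proves the codimension estimate for a given $\delta$ once $\deg\cL$ is large in terms of $\delta$. For $\mathrm{GL}_j$ and $\deg\cL>2g-2$, Chaudouard \cite[\S2.2]{Ch} proves it on the elliptic locus if $p>3+j(2g-2)+j(j-1)\deg\cL$. See also \cite[Thm.~5.10]{dCZ} for a support theorem for logarithmic $\mathrm{GL}_j$-Higgs bundles when $p>j$.

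Theorem \ref{thmA} covers all groups and the whole base, with a bound on $p$ that depends only on $G$. It reaches the critical degree $2g-2$, where the canonical case lies. In that degree the classification is new, to our knowledge, even over $\mathbb C$.

\subsubsection*{Cohomological bound}

\begin{introthm}[Cohomological bound]\label{thmB}
If $\cL$ is not resonant, then
\[\tau_{>2n}Rh_*(IC_M[-\dim M])=0.\]
\end{introthm}

The two proofs of this bound in \cite{dCFFM} use good moduli spaces and symplectic singularities, and both need $p=0$. We add a pole with nilpotent residue and a flag. The resulting moduli space is rationally smooth if $\cL$ is not resonant, and Springer theory locates $IC_M$ inside its direct image. Such parabolic spaces were used for $\mathrm{GL}_j$ in coprime degree in \cite[\S8]{HMMS}, and flags were used to study the intersection cohomology of moduli of vector bundles in \cite{FST}. We make no assertion about the bound for resonant $\cL$.

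\subsubsection*{$\delta$-regularity}

\begin{introthm}[$\delta$-regularity]\label{thmC}
The group scheme $P^\circ\to A$ is $\delta$-regular if and only if $\cL$ is not resonant.
\end{introthm}

In place of the Poisson structure used in \cite{dCFFM}, we differentiate the tautological section of the normalized cameral curve along $Z$. This is the classical approach to Severi's inequality; cf.\ \cite{AC} and \cite[\S2.2]{Ch}. For $p>0$ the derivative can have a kernel, because branch points may move inseparably. The main new step, Proposition \ref{prop:clifford}, shows that the image then loses at least as many dimensions as the kernel gains. It combines Clifford's theorem for vector bundles with a count of roots. For a related use of Clifford's theorem in the study of local systems, see \cite{LL}.

\subsection{Notation and setup}

From now on $k$ is algebraically closed. Let $N$ be the number of positive roots, and set
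\[
q=\deg\cL,\qquad \cN=\cL\otimes\omega_C^{-1},\qquad \kappa=\deg\cN\geq0.
\]
Then $n=Nq+(g-1)\dim T+\dim Z_G$. Since $p\nmid|W|$, representations of subgroups of $W$ decompose over $k$ as they do over $\mathbb C$. We write $\fg=\fg'\oplus\mathfrak z$, with $\fg'$ the derived algebra and $\mathfrak z$ the center. We use the following known facts.

\begin{enumerate}[(F1)]
\item The space $M$ is an irreducible quasiprojective adequate moduli space, $h$ is proper, and the stable locus is nonempty. This locus is open and saturated. Each stable point is alone in its fiber over $M$, and its automorphism group has dimension $\dim Z_G$ \cite[Thm.~C, Lem.~3.24, 3.25]{dCFFM}.

\item A $G$-Higgs bundle $(E,\theta)$ is semistable if and only if $(\ad E,\ad\theta)$ is \cite[Lem.~A.4]{dCFFM}. A morphism between semistable Higgs vector bundles of degree $0$ has constant rank, and its kernel and image are semistable of degree $0$.

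\item A nilpotent $e\in\fg$ has an associated cocharacter $\nu$, with grading $\fg=\bigoplus\fg_i$ and parabolic $Q$ with Lie algebra $\fg_{\geq0}$. We have $e\in\fg_2$, $[e,\fg_{\geq0}]=\fg_{\geq2}$ and $\ker\ad e\subseteq\fg_{\geq0}$ \cite[\S5]{Jan}. A twisted section of $\ad E$ that is generically conjugate to $e$ determines a reduction $E_Q$, in which it takes values in $\fg_{\geq2}$ and generically in $Q\cdot e$ \cite[proof of Lem.~3.10]{dCFFM}. Moreover $(\ad e)^i\colon\fg_{-i}\to\fg_i$ is bijective. Indeed, $(e,\nu)$ comes from a homomorphism $\mathrm{SL}_2\to G$ \cite{McN}, and the weights on $\fg$ are at most $2\hh-2$, so $\fg$ decomposes under $\mathrm{SL}_2$ as in characteristic zero.

\item Some element of $W$ has an eigenvalue of order $m$ on $\fa$ if and only if $m$ divides a degree of $W$ \cite[Thm.~3.4]{Spr}. In that case $m\leq\hh$.
\end{enumerate}

\section{Weyl groups}

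\subsection{Resonant integers}

\begin{lemma}\label{lem:res}
If $m\geq1$ is not resonant, then $\dim\fa^\chi\leq\dim\fa^\Gamma$ for every subgroup $\Gamma\subseteq W$ and every character $\chi$ of $\Gamma$ of order $m$.
\end{lemma}

\begin{proof}
Choose $\dim\fa^\Gamma$ roots that form a basis of $(\fa^\Gamma)^\vee$. If the inequality fails, then $m\geq2$ and these roots vanish on some nonzero $v\in\fa^\chi$. The group generated by $\Gamma$ and their reflections has no nonzero invariant vector, and it acts on $v$ by a character of order $m$. So $m$ is resonant.
\end{proof}

\begin{prop}\label{prop:table}
The resonant integers of the simple groups are those tabulated in the Introduction.
\end{prop}

\begin{proof}
By (F4), a resonant $m$ divides a degree of $W$. Let $(\Gamma,\chi)$ exhibit the resonance, and let $0\neq v\in\fa^\chi$.

In type $A_{j-1}$, the group $\Gamma$ is transitive on $j$ letters and $\chi$ is trivial on the stabilizer of a letter. Hence $m\mid j$. A $j$-cycle gives the converse.

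In types $B,C,D$, each basis vector is sent to its negative by some element of $\Gamma$, since otherwise its orbit sum would be a nonzero invariant. Looking at a nonzero coordinate of $v$, we see that $m$ is even. Conversely, for even $m\leq\hh$, take the elements of $W$ that act on the first $m/2$ coordinates by a power of a negative $(m/2)$-cycle and on the others by signs.

In the remaining types, the table lists all divisors $m\geq2$ of the degrees except $4,5,8$ for $E_6$, $5,7,9$ for $E_7$, and $7$ for $E_8$. We first check that the listed integers are resonant. If $-1\in W$ and $m$ is even, take an eigenvector $v$ given by (F4) and the group $\{w: wv\in\mu_mv\}$, which contains $-1$. The full-rank subsystems
\[
A_2\subset G_2,\quad A_2^2\subset F_4,\quad A_1A_5\subset E_6,\quad A_2A_5\subset E_7,\quad A_8,\,A_4^2\subset E_8
\]
account for all other entries except $9,12$ for $E_6$ and $15$ for $E_8$. For $12$, use a Coxeter element. For $9$ and $15$, the characteristic polynomial of an element given by (F4) is the $m$-th cyclotomic polynomial, so this element has no fixed vector.

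Each omitted $m$ is a power of a prime $l$ not dividing the order of the center of the simply connected complex group. Suppose that $m$ is resonant. Pairing with an eigenvector defined over $\mathbb Q(\zeta_m)$ maps the weight lattice onto a fractional ideal $I$, and $\Gamma$ acts trivially on $I/(1-\zeta_m)I\cong\mathbb Z/l$. So $\Gamma$ fixes an element of order $l$ in the maximal torus. The centralizer of this element is connected and its Weyl group contains $\Gamma$, so it is semisimple. By the Borel--de Siebenthal classification, the only possibilities are $A_1A_5\subset E_6$ with $l=2$ and $A_2A_5\subset E_7$ with $l=3$. The type $A$ case then gives $m\mid6$, a contradiction.
\end{proof}

\subsection{Subspaces containing many roots}

\begin{context}\label{cont:U}
Let $U_{\mathbb Q}$ be an irreducible constituent, of dimension $r$, of the rational span of the coroots under a subgroup of $W$. Let $\Gamma$ be the image of that subgroup in $\mathrm{GL}(U_{\mathbb Q})$, and let $U$ be the corresponding representation over $k$.
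\end{context}

The representation $U_{\mathbb Q}$ occurs in a single simple factor, so $r\leq\hh-1$. Since $p\nmid2|\Gamma|$, the space $U$ has a nondegenerate invariant symmetric form, as $U_{\mathbb Q}$ does. The \emph{root} of a reflection in $\Gamma$ is the equation of its mirror, an element of $U^\vee$ up to a scalar. Let $K/k$ be a field extension and $S\subseteq U_K$ a subspace. We call a subspace $H\subseteq U^\vee$ \emph{transverse} to $S$ if $H_K\to S^\vee$ is bijective.

\begin{lemma}\label{lem:roots}
Suppose that $\Gamma$ contains a reflection, and let $s=\dim S$.
\begin{enumerate}[(i)]
\item The group $\Gamma$ contains at most $r\hh/2$ reflections.
\item For each conjugacy class of reflections, some $H$ transverse to $S$ contains the roots of at least $s$ members of the class.
\item If $2s>r$, then some $H$ transverse to $S$ contains the roots of a proportion at least $(2s-r)/(\hh-1)$ of every conjugacy class of reflections.
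\end{enumerate}
\end{lemma}

\begin{proof}
A conjugacy class of reflections generates a normal subgroup, which has no invariants by irreducibility. So the roots of the class span $U^\vee$, which gives (ii).

Let $R$ be the subgroup generated by all reflections. Then $U=U_1\oplus\dots\oplus U_j$ and $R=W(\Psi)^j$, where $\Psi$ is an irreducible root system of rank $\rho=r/j$, and $\Gamma$ permutes the factors transitively. A Coxeter element of one factor lifts to $W$, so the Coxeter number of $\Psi$ satisfies $\hh_\Psi\leq\hh$ by (F4). There are $r\hh_\Psi/2$ reflections, which gives (i).

For (iii), put $\varsigma=\hh_\Psi-1$ if $\Psi$ has type $E$ or $F$, and $\varsigma=\rho$ otherwise.

\smallskip
\noindent\emph{Step 1. For $0\leq u\leq\rho$, some $u$-dimensional subspace of $U_i^\vee$ contains a proportion at least $(2u-\rho)/\varsigma$ of the roots of each length.}

Only the range $\rho/2<u<\rho$ needs checking. In type $A$, take the span of $A_u$. In types $B,C,D$, take a coordinate subspace. The proportions that occur are
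\[
\frac{u(u+1)}{\rho(\rho+1)},\qquad\frac{u(u-1)}{\rho(\rho-1)},\qquad\frac u\rho .
\]
Each is at least $(2u-\rho)/\rho$, because $(\rho-u)(\rho-u\pm1)\geq0$. In type $F_4$, the span of $B_3$ gives proportions at least $1/4>2/11$. In types $E_6,E_7,E_8$, the span of $D_u$ contains $u(u-1)$ of the $36,63,120$ positive roots. This suffices for $\varsigma=11,17,29$ respectively.

\smallskip
\noindent\emph{Step 2. We have $j\varsigma\leq\hh-1$.}

If $\varsigma=\rho$, this says that $r\leq\hh-1$. For $\Psi$ of type $E$ or $F$, we show that $j\hh_\Psi\leq\hh$. If the simple factor of $G$ in which $U_{\mathbb Q}$ occurs is exceptional, then either $j=1$, or $j=2$, $\Psi=F_4$ and that factor is $E_8$. Both cases are clear. If the factor is classical, then $U_{\mathbb Q}$ is a quotient of a permutation representation on at most $\hh+2$ letters. So it contains a vector $v\neq0$ with $|\Gamma v|\leq\hh+2$. A nonzero orbit of $W(\Psi)$ has at least $24,27,56,240$ elements for $F_4,E_6,E_7,E_8$, hence at least $\hh_\Psi+2$. If $v$ has $i$ nonzero components, its translates have at least $j/i$ different supports. Therefore
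\[
|\Gamma v|\geq(j/i)(\hh_\Psi+2)^i\geq j(\hh_\Psi+2),
\]
and $j\hh_\Psi\leq\hh$ follows.

\smallskip
\noindent\emph{Step 3.} The line $\bigwedge^sS$ has a nonzero component in some summand $\bigotimes_i\bigwedge^{s_i}U_{i,K}$ with $\sum s_i=s$. Choose $H_i\subseteq U_i^\vee$ of dimension $s_i$ as in Step 1, and let $H=\bigoplus H_i$. By a theorem of Steinberg, the exterior powers of the reflection representation of $W(\Psi)$ are absolutely irreducible \cite[Thm.~5.1.4]{GP}. So the $R$-translates of $\bigwedge^sH$ span $\bigotimes_i\bigwedge^{s_i}U_i^\vee$, and some translate of $H$ is transverse to $S$. Each $\Gamma$-class of reflections is spread evenly over the $j$ factors. The proportion of its roots in this translate is thus at least
\[
\frac1j\sum_i\frac{2s_i-\rho}{\varsigma}=\frac{2s-r}{j\varsigma}\geq\frac{2s-r}{\hh-1}.\qedhere
\]
\end{proof}

\section{Cohomological bound for the Hitchin morphism}

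\subsection{Strongly parabolic Higgs bundles}

Fix $x\in C(k)$, and let $h'\colon M'\to A'$ be the Hitchin fibration of degree $d$ for $\cL(x)$. Let $\mathscr X$ be the stack of triples $(E,\theta,B)$, where $(E,\theta)$ is an $\cL(x)$-valued $G$-Higgs bundle, $B$ is a Borel subgroup of $\mathrm{Aut}(E_x)$, and the residue of $\theta$ at $x$ lies in the nilradical $\fn$ of $\fb=\mathrm{Lie}\,B$. Let $\cB\subset\ad E$ be the subsheaf of sections whose value at $x$ lies in $\fb$.

The next lemma adapts the stratification argument of \cite[\S2.10]{BD} and \cite[Lem.~3.10]{dCFFM}. For $\cL=\omega_C$ over $\mathbb C$, see also \cite{BKV}.

\begin{lemma}\label{lem:fibers}
The fibers of $\mathscr X\to A'$ have dimension at most $n+N-\dim Z_G$.
\end{lemma}

\begin{proof}
By scaling $\theta$ to zero and using semicontinuity, it suffices to treat the fiber over $0$. Fix $(e,\nu,Q)$ as in (F3), with $\nu$ in $T$, and a Borel subgroup $B\supset T$. Let $\mathscr Y$ be the stack of $Q$-bundles $E_Q$ with a reduction to $Q\cap B$ at $x$ and a section $\theta$ of $E_Q(\fg_{\geq2})\otimes\cL(x)$ that lies generically in $Q\cdot e$ and has residue in $\fn$. By (F3), finitely many such stacks map representably and jointly surjectively to the zero fiber.

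The filtration of $\fg$ induces a filtration $\cB_{\geq i}$ of $\cB$, with graded pieces $\cB_i$. Note that $\fb\cap\fg_i=\fn\cap\fg_i$ for $i\neq0$. The deformation complex of $\mathscr Y$ is
\[
\ad\theta\colon\cB_{\geq0}\to\cB_{\geq2}\otimes\cL(x).
\]
Its differential is generically surjective, so its $\mathbb H^2$ vanishes. Hence $\mathscr Y$ is smooth, of dimension
\[
(q+1)\dim\fg_{\geq2}-\chi(\cB_0)-\chi(\cB_1).
\]
Write $\dim\fg_0=\dim T+2N_0$. The sheaf $\cB_0$ has colength $N_0$ in a bundle of degree $0$, so
\[
-\chi(\cB_0)=(g-1)\dim T+(2g-1)N_0\leq(g-1)\dim T+(q+1)N_0.
\]
The invariant form gives $\cB_{-1}\cong\cB_1^\vee(-x)$, and $\ad\theta\colon\cB_{-1}\to\cB_1\otimes\cL(x)$ is injective. Comparing degrees, we get $-2\deg\cB_1\leq(q+2)\dim\fg_1$. Thus
\[
-\chi(\cB_1)\leq(q/2+g)\dim\fg_1\leq(q+1)\dim\fg_1.
\]
Since $N_0+\dim\fg_{\geq1}=N$, the total is at most $(g-1)\dim T+(q+1)N=n+N-\dim Z_G$.
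\end{proof}

\subsection{A rationally smooth moduli space}

Let $Y$ parametrize semistable $\cL(x)$-valued $G$-Higgs bundles of degree $d$ with a trivialization of $E_x$. By (F2), an automorphism of $(E,\theta)$ that is trivial at $x$ acts trivially on $\ad E$. It is then central, hence trivial. Likewise, an infinitesimal automorphism vanishing at $x$ is zero. So $Y$ is an algebraic space. It is adequately affine over $M'$, and therefore affine over $M'$ \cite[Thm.~4.3.1]{Alp}. The group $\overline G=G/Z_G$ acts on $Y$ with quotient $M'$, and the residue gives an equivariant map $\res\colon Y\to\fg$.

Let $\widetilde Y$ be the pullback of the Springer resolution along $\res$. It parametrizes pairs $(y,B)$ with $\res(y)\in\fn$, and $[\widetilde Y/G]$ is open in $\mathscr X$. Choose a strictly dominant weight $\lambda$ of $\overline G$ that vanishes on no $W$-conjugate of a fundamental coweight. It defines a linearized line bundle on $\widetilde Y$ that is ample over $Y$. Geometric invariant theory over $M'$ gives a projective morphism
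\[
f\colon\widetilde M=\widetilde Y^{ss}/\!\!/\overline G\longrightarrow M'.
\]
We use the following instance of the Hilbert--Mumford criterion, in which $\lambda$ is viewed as a dominant character of $B$:
\begin{equation}\label{eq:HM}
\text{if $\nu\colon\mathbb G_m\to B$, $\lim_{t\to0}\nu(t)y$ exists and $\langle\lambda,\nu\rangle>0$, then $(y,B)$ is unstable.}
\end{equation}

\begin{lemma}\label{lem:stable}
Every point of $\widetilde Y^{ss}$ is stable for $\overline G$.
\end{lemma}

\begin{proof}
Otherwise some semistable $(y,B)$ is fixed by a noncentral cocharacter $\nu$. Then $(E,\theta)$ reduces to the Levi subgroup centralizing $\nu$. The center of this Levi subgroup fixes $y$ and lies in $B$. It contains a multiple $\nu'$ of a conjugate of a fundamental coweight. As $\langle\lambda,\nu'\rangle\neq0$, one of $\pm\nu'$ contradicts \eqref{eq:HM}.
\end{proof}

\begin{prop}\label{prop:smooth}
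If $\cL$ is not resonant, then $\widetilde Y^{ss}$ is smooth.
\end{prop}

\begin{proof}
The central component of $\theta$ ranges freely over $\mathfrak z\otimes H^0(\cL)$, so we may disregard it. By Serre duality and $\fn^\perp=\fb$, the remaining obstruction space at $(E,\theta,B)$ is dual to
\[
\{\psi\in H^0(E(\fg')\otimes\cN^{-1}):\ \psi(x)\in\fb,\ [\theta,\psi]=0\}.
\]
Suppose that this space contains $\psi\neq0$. Then $\psi$ is a nonzero morphism of Higgs bundles $(\cN,0)\to(\ad E,\ad\theta)$, so $\kappa=0$ by (F2).

\smallskip
\noindent\emph{Case 1: $\psi$ is not nilpotent.} Some basic invariant of $\psi$ is a nonzero section of a power of $\cN^{-1}$. So $\cN$ has finite order $m$, dividing a degree of $W$. On the connected \'etale $\mu_m$-cover that trivializes $\cN$, the invariants of $\psi$ are constant. Hence the semisimple part $\psi_s$ is a section of $E(G\cdot v)$ over this cover, for some nonzero $v\in\ft\cap\fg'$. The Galois group multiplies $\psi_s$ by the elements of $\mu_m$. It follows that $\Gamma=\{w\in W:wv\in\mu_mv\}$ acts on $v$ by a character of order $m$.

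Since $m$ is not resonant, $\Gamma$ fixes a nonzero element $\nu$ of the coroot lattice. The centralizer of $v$ is a Levi subgroup whose Weyl group lies in $\Gamma$, so it centralizes $\nu$. Thus $\gamma\cdot v\mapsto\gamma\nu\gamma^{-1}$, for $\gamma\in G$, is a well-defined map on $G\cdot v$. It is $\mu_m$-invariant because $\Gamma$ fixes $\nu$. Applying it to $\psi_s$ gives a noncentral homomorphism $\mathbb G_m\to\mathrm{Aut}(E)$, defined over $C$. This homomorphism fixes $\theta$, which commutes with $\psi_s$. At $x$ it lands in $B$, because $\psi_s(x)$ is tangent to a maximal torus of $B$. This contradicts Lemma \ref{lem:stable}.

\smallskip
\noindent\emph{Case 2: $\psi$ is nilpotent.} Apply (F3) to $\psi$ to get $\nu$ and $E_Q$. As $\theta$ commutes with $\psi$, it takes values in $\fg_{\geq0}$. The filtration $E_Q(\fg_{\geq i})$ agrees generically with the monodromy filtration of $\ad\psi$. The latter is built from the kernels and images of the powers of $\ad\psi$, so by (F2) it consists of Higgs subbundles of degree $0$. The two filtrations therefore coincide, and their graded pieces are semistable of degree $0$.

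Choose the trivialization $y$ in $E_Q|_x$, in such a way that $B$ contains a maximal torus through $\nu$. Conjugation by $\nu(t)$ degenerates $(E,\theta)$ to its associated graded, which is semistable by (F2). So $\lim_{t\to0}\nu(t)y$ exists in $Y$.

For $i>0$, the map $(\ad\psi)^i$ from the graded piece of index $-i$ to the twisted piece of index $i$ is injective. Both bundles have degree $0$ and the same rank, so it is bijective at $x$. Let $e_2$ be the component of $\psi(x)$ in $\fg_2$. Then $e_2\in\fn$, and $(\ad e_2)^i\colon\fg_{-i}\to\fg_i$ is bijective. A nonzero term in the determinant of this map shows that twice the sum of the roots of $\fg_i$ is a sum of $B$-positive roots. Hence
\[
\sum_\alpha\langle\alpha,\nu\rangle\,\alpha=\sum_{i>0}2i\sum_{\langle\alpha,\nu\rangle=i}\alpha
\]
is a nonempty sum of positive roots. The left side corresponds to $\nu$ under the Killing form, so $\langle\lambda,\nu\rangle>0$. This contradicts \eqref{eq:HM}.
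\end{proof}

\subsection{The Springer summand}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{lem:stable} and Proposition \ref{prop:smooth}, $\widetilde M$ is the coarse space of the smooth stack $[\widetilde Y^{ss}/\overline G]$, which has finite inertia. Pushing forward to a coarse space preserves both the constant sheaf and the intersection complex \cite[Lem.~6.11, Ex.~6.14]{dCFFM}. So $\widetilde M$ is rationally smooth, and $Rf_*\Ql$ is a semisimple complex by the Decomposition Theorem.

The stack $[\res^{-1}(0)/G]$ parametrizes semistable $\cL$-valued Higgs bundles of degree $d$. It induces a finite injective map $\iota\colon M\to M'$, lying over the inclusion $A\subseteq A'$.

Let $Y^s\subseteq Y$ be the locus of stable Higgs bundles, and $M'^s$ its image in $M'$. By (F1), the points of $Y^s$ are stable for $\overline G$. So all points of $\widetilde Y$ above $Y^s$ are stable, and $[Y^s/\overline G]\to M'^s$ is a coarse space. By proper base change, $Rf_*\Ql|_{M'^s}$ is the pushforward from $[Y^s/\overline G]$ of $\res^*\mathcal K$, where $\mathcal K$ is the direct image of $\Ql$ under the Springer resolution.

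The Springer resolution is semismall, with source of dimension $2N$ and fiber of dimension $N$ over $0$. So the skyscraper sheaf at $0$, placed in degree $2N$, is an equivariant direct summand of $\mathcal K$ \cite{BM}. Hence $\iota_*\Ql[-2N]$ is a summand of $Rf_*\Ql$ over $M'^s$. This open set meets $\iota(M)$ by (F1). By semisimplicity,
\[
\iota_*IC_M[-\dim M-2N]\quad\text{is a direct summand of}\quad Rf_*\Ql .
\]
The proper map $h'\circ f$ has fibers of dimension at most $n+N$, by Lemma \ref{lem:fibers}. So $R(h'\circ f)_*\Ql$ lives in degrees at most $2n+2N$. It follows that $Rh_*(IC_M[-\dim M])$ lives in degrees at most $2n$.
\end{proof}

\section{\texorpdfstring{$\delta$}{delta}-regularity}

\subsection{The Abelian part of the group of symmetries}

Let $a$ be a geometric point of $A$, with cameral cover $\pi_a\colon\mathcal C_a\to C$, which may be nonreduced. Let $\pi\colon X\to C$ be the normalization of a reduced irreducible component of $\mathcal C_a$, and let $W_X\subseteq W$ be the stabilizer of that component. The curve $X$ carries a tautological section
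\[
t\in(H^0(X,\pi^*\cL)\otimes\ft)^{W_X}.
\]
An element of $W_X$ acts trivially on $X$ if and only if it fixes all the values of $t$. For reduced $\mathcal C_a$, the following formula is in \cite[\S4]{Ngo}.

\begin{lemma}\label{lem:ab}
We have $\delta^{\rm ab}(a)=\dim(H^1(X,\cO_X)\otimes\ft)^{W_X}$.
\end{lemma}

\begin{proof}
The group $P_a^\circ$ parametrizes torsors under the regular centralizer $J_a$. This is a subsheaf of $(\pi_{a*}T)^W$ with quotient killed by $2$ \cite[Cor.~2.6, Prop.~4.11]{dCFFM}. The inclusion $J_a\to\pi_{a*}T$ and the map $2\sum_ww\colon\pi_{a*}T\to J_a$ induce homomorphisms between $P^\circ_a$ and $\mathrm{Pic}^0(\mathcal C_a)\otimes X_*(T)$. Their two composites are $2|W|$ and $2\sum_ww$.

The Abelian quotient of $\mathrm{Pic}^0(\mathcal C_a)$ is the Jacobian $\mathrm{Jac}$ of the normalization of $(\mathcal C_a)_{\rm red}$ \cite[\S9.2]{BLR}. So the Abelian quotient of $P_a^\circ$ is isogenous to the image of $\sum_ww$ on $\mathrm{Jac}\otimes X_*(T)$. Since $p\nmid|W|$, the Lie algebra of this image is the space of $W$-invariants. Finally, $W$ permutes the components of $\mathcal C_a$ transitively.
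\end{proof}

The base $A$ is the product of $\mathfrak z\otimes H^0(\cL)$ with the Hitchin base of $G/Z_G$, and $\mathcal C_a$ depends only on the second coordinate. The center contributes $g\dim Z_G$ to both $n$ and $\delta^{\rm ab}$. So $\delta$ is pulled back from the base of $G/Z_G$, and \emph{we assume from now on that $G$ is semisimple}. Riemann--Roch then gives
\begin{equation}\label{eq:dimA}
\dim A=n+\kappa\dim T.
\end{equation}

Set $V_a=(\pi_*\omega_X\otimes\ft)^{W_X}\otimes\cN$, a vector bundle on $C$ of rank at most $\dim T$. Lemma \ref{lem:ab}, Serre duality, Riemann--Roch and $\ft\cong\ft^\vee$ give
\begin{equation}\label{eq:RR}
h^0(V_a)=\delta^{\rm ab}(a)+\kappa\rank V_a-\dim\ft^{W_X}+\dim(H^0(X,\pi^*\cN^{-1})\otimes\ft)^{W_X}.
\end{equation}

We normalize orders of vanishing on covers of $C$ so that a uniformizer of $C$ has order $1$. Since $\pi$ is tame, $V_a$ is the sheaf of invariant rational sections of $\ft\otimes\pi^*\cL$ that have order $>-1$ at every point.

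\subsection{Conditions imposed by highly tangent branch points}

In this subsection $p>0$, and $(\Gamma,U)$ is as in Context \ref{cont:U}. We work over an algebraically closed extension of $k$, with an arbitrary smooth connected Galois cover $\pi\colon X\to C$ with group $\Gamma$. Put $V=(\pi_*\omega_X\otimes U)^\Gamma\otimes\cN$.

Let $\Sigma$ be a set of branch points, none of which lies in $C(k)$. For $x\in\Sigma$, let $c_x\geq1$ be the codimension in $U$ of the invariants of an inertia group at $x$. Let $\Sigma_1=\{x\in\Sigma:c_x=1\}$. At a point $y$ above $\Sigma_1$ the inertia group is generated by a reflection, whose root we call $\alpha_y$.

Let $V'\subseteq V$ be the subsheaf of sections $\sigma$ that have order $\geq0$ above $\Sigma$, and such that $\alpha_y(\sigma)$ has order $\geq p/2$ at each $y$ above $\Sigma_1$.

\begin{prop}\label{prop:clifford}
Suppose that $H^0(V')$ contains a nonzero regular section $t$ of $U\otimes\pi^*\cL$. Then $h^0(V')\leq h^0(V)-|\Sigma|$.
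\end{prop}

\begin{proof}
Put $b=|\Sigma_1|$, $c=\sum_{x\in\Sigma}c_x$ and $\Delta=h^0(V)-h^0(V')$. Since $c+b\geq2|\Sigma|$, it suffices to prove that
\begin{equation}\label{eq:goal}
2\Delta>c+b-2.
\end{equation}
Among invariant rational sections, the lattices defined by ``order $\geq0$'' and by ``order $>-1$'' are dual to each other. We use this to describe Serre duals.

\smallskip
\noindent\emph{Step 1. We have $2\Delta\geq c$.}

Let $V''\supseteq V'$ be the subsheaf of $V$ defined by order $\geq0$ above $\Sigma$. It has colength $c$. Let $\cF_0\subseteq\cF_1$ be the Serre duals of $V$ and $V''$. The sheaf $\cF_0$ consists of the invariant regular sections of $U^\vee\otimes\pi^*\cN^{-1}$, while $\cF_1$ allows order $>-1$ above $\Sigma$.

Since $\chi(\omega_C\otimes\cN^2)=g-1+2\kappa>0$, there is a nonzero $\eta\in H^0(\omega_C\otimes\cN^2)$ defined over $k$. It vanishes at no point of $\Sigma$. The invariant form on $U^\vee$ therefore gives a nondegenerate pairing
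\[
(\varphi,\varphi')\longmapsto\sum_{x\in\Sigma}\mathrm{Res}_x\,\eta\,\langle\varphi,\varphi'\rangle
\]
on the $c$-dimensional space $\cF_1/\cF_0$; it pairs terms of order $-\beta$ with terms of order $\beta-1$. By the residue theorem, the image of $H^0(\cF_1)$ is isotropic. Hence
\[
\Delta\geq h^0(V)-h^0(V'')=c-\bigl(h^0(\cF_1)-h^0(\cF_0)\bigr)\geq c/2.
\]
This proves \eqref{eq:goal} when $b\leq1$. From now on, $b\geq2$.

\smallskip
\noindent\emph{Step 2. Degrees of subsheaves.}

Let $\cS\subseteq U\otimes\cO_X$ be the subsheaf of sections $\sigma$ such that $\alpha_y(\sigma)$ has order $\geq p/2$ at each $y$ above $\Sigma_1$. Then $\deg\cS/|\Gamma|=-pb/2$. For $0\leq s\leq r$, let $\epsilon(s)\geq0$ be the minimum of $-\deg\mathcal A/|\Gamma|$ over all subsheaves $\mathcal A\subseteq\cS$ of rank $s$.

Suppose that $H\subseteq U^\vee$ is transverse to the generic fiber of $\mathcal A$. The determinant of $\mathcal A\to H^\vee\otimes\cO_X$ is nonzero, and it has order $\geq p/2$ at each $y$ with $\alpha_y\in H$. As $y$ runs over the fiber of $x\in\Sigma_1$, its reflection runs evenly over a conjugacy class. If $\vartheta_x$ is the proportion of this class whose roots lie in $H$, then
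\[
-\frac{\deg\mathcal A}{|\Gamma|}\geq\frac p2\sum_{x\in\Sigma_1}\vartheta_x.
\]
By Lemma \ref{lem:roots}(i), some class accounts for at least $2b/(r\hh)$ points of $\Sigma_1$ per member. Parts (ii) and (iii) of that lemma, with $p>2(\hh-1)$, now give
\begin{equation}\label{eq:eps}
\frac{\epsilon(s)}b\geq\frac{sp}{r\hh}\quad\text{for all }s,\qquad\qquad\frac{\epsilon(s)}b>2s-r\quad\text{if }2s>r.
\end{equation}
The section $t$ embeds $\pi^*\cL^{-1}$ in $\cS$, so $\epsilon(1)\leq q$. Hence
\begin{equation}\label{eq:b}
b\leq r\hh q/p.
\end{equation}

Let $\cF$ be the Serre dual of $V'$, and let $l=c+b(p-1)/2$ be the length of $V/V'$. We claim that every subsheaf $\mathcal E\subseteq\cF$ of rank $r-s$ satisfies
\begin{equation}\label{eq:sub}
\deg\mathcal E\leq l-c/2-\epsilon(s)-(r-s)\kappa.
\end{equation}
Indeed, $\pi^*(\cF\otimes\cN)$ is contained in $\cS^\vee$ away from $\Sigma\setminus\Sigma_1$. Above $x\in\Sigma\setminus\Sigma_1$, it contains $\cS^\vee$ with colength $|\Gamma|c_x/2$, because the eigenvalues of inertia are stable under inversion. Passing to annihilators shows that a subsheaf of $\cS^\vee$ of rank $r-s$ has degree at most $|\Gamma|(pb/2-\epsilon(s))$. So $\deg(\mathcal E\otimes\cN)\leq(c-b)/2+pb/2-\epsilon(s)$, which is \eqref{eq:sub}.

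\smallskip
\noindent\emph{Step 3. Clifford's inequality.}

A semistable bundle of slope in $[0,2g-2]$ satisfies $h^0\leq\frac12\deg+\rank$. This is \cite[Thm.~2.1]{BGN}, whose proof works in any characteristic; for $g=1$ it is clear. Let $\cF'\subseteq\cF$ be the part of the Harder--Narasimhan filtration with slopes $\geq0$, and let $\cF^+\subseteq\cF'$ be the part with slopes $>2g-2$. Put $s=r-\rank\cF^+$. Then
\[
h^0(\cF)\leq\deg\cF^+-(r-s)(g-1)+\tfrac12\deg(\cF'/\cF^+)+s.
\]
Apply \eqref{eq:sub} to $\cF^+$ and to $\cF'$, and use $\Delta\geq l-h^0(\cF)$. With $q^*=q+\kappa$, we obtain
\[
2\Delta\geq c+\epsilon(s)+(r-s)q^*-2s.
\]
Context \ref{context} gives $q^*\geq2$. Put $\tau=\epsilon(s)/b$. To prove \eqref{eq:goal}, it remains to show that
\[
\Xi:=b(\tau-1)+(r-s)q^*-2s+2>0.
\]

If $\tau\geq1$, then $b\geq2$ and $q^*\geq2$ give $\Xi\geq2(\tau-(2s-r))$. This is clearly positive when $2s\leq r$, and it is positive by \eqref{eq:eps} otherwise.

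If $\tau<1$, then $s<r\hh/p$ by \eqref{eq:eps}. By \eqref{eq:eps} and \eqref{eq:b}, we have $b(\tau-1)\geq q^*(s-r\hh/p)$. Therefore
\[
\Xi\geq rq^*\Bigl(1-\frac\hh p\Bigr)-2s+2>2r\Bigl(1-\frac{2\hh}p\Bigr)+2\geq2-\frac{2r}p>0,
\]
where we used $2\hh\leq p+1$ and $r<p$.
\end{proof}

\subsection{The dimension of a family of cameral curves}

\begin{thm}\label{thm:dim}
Let $Z\subseteq A$ be an irreducible subvariety, with geometric generic point $a$. Then $\dim Z\leq h^0(V_a)$.
\end{thm}

\begin{proof}
\emph{Step 1. A field of definition.}

Let $K_0$ be a separable closure of $k(Z)$. The function field of a reduced component of the cameral curve over $K_0$ is Galois over $K_0(C)$, of degree prime to $p$. Let $K$ be obtained from $K_0$ by adjoining the coordinates of the geometric branch points of this extension, and let $X$ be the normalization of the component over $K$.

Tame ramification indices are unchanged by inseparable base change. So $X\to C_K$ is \'etale outside these points, which are now rational. Given a branch point $x$, choose $z\in k(C)$ that is \'etale at $x$, and put $u=z-z(x)$. Since $K$ is separably closed, the completed local fields of $X$ above $x$ have the form $K((u^{1/e}))$. In particular, $X$ is smooth over $K$.

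The field $K$ is separable algebraic over a finitely generated extension of $k$ of transcendence degree $\dim Z$. So $\mathfrak D=\mathrm{Der}_k(K)$ has dimension $\dim Z$ over $K$.

\smallskip
\noindent\emph{Step 2. The derivative of $t$.}

Each $\xi\in\mathfrak D$ extends uniquely to a derivation $\partial_\xi$ of $K(X)$ that kills $k(C)$. It commutes with $W_X$. As $\ft$ and $\cL$ are defined over $k$, it acts on rational sections of $\ft\otimes\pi^*\cL$, and it preserves regularity away from the branch points. At a branch point $x$ we have
\begin{equation}\label{eq:der}
\partial_\xi\sum_\beta f_\beta u^\beta=\sum_\beta\xi(f_\beta)u^\beta-\xi(z(x))\sum_\beta\beta f_\beta u^{\beta-1}.
\end{equation}
So $\partial_\xi t$ has order $>-1$ everywhere, and we get a $K$-linear map
\[
\partial\colon\mathfrak D\to H^0(V_a),\qquad\xi\mapsto\partial_\xi t.
\]
Since $a$ is the image of $t$ under the Chevalley map, every $\xi\in\ker\partial$ kills $k(Z)$. If it also kills $z(x)$ for every branch point $x$, then it is zero, by the construction of $K$. So there is a set $\Sigma$ of branch points such that $\xi\mapsto(\xi(z(x)))_{x\in\Sigma}$ is an isomorphism $\ker\partial\to K^\Sigma$. No point of $\Sigma$ lies in $C(k)$.

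\smallskip
\noindent\emph{Step 3. Tangency along $\Sigma$.}

Let $y$ lie above $x\in\Sigma$. Let $\alpha\in\ft^\vee$ be an eigenvector of the inertia group at $y$, with nontrivial character and with $\alpha(t)\neq0$. Such an $\alpha$ exists, because inertia does not fix all the values of $t$. The order $\beta$ of $\alpha(t)$ at $y$ is positive, and all exponents of $\alpha(t)$ lie in $\beta+\mathbb Z$.

Take $\xi\in\ker\partial$ with $\xi(z(x))\neq0$. The coefficient of $u^{\beta-1}$ in \eqref{eq:der} shows that $\beta=0$ in $K$. If $p=0$ this is impossible, so $\Sigma$ is empty, $\partial$ is injective, and we are done. If $p>0$, then \eqref{eq:der} gives
\begin{equation}\label{eq:tangent}
\beta\in p\,\mathbb Z_{(p)},\qquad\text{and $\alpha(\partial_\xi t)$ has order $\geq\beta$ for every }\xi\in\mathfrak D.
\end{equation}

\smallskip
\noindent\emph{Step 4. Conclusion.}

Extend scalars to $\overline K$. Decompose $\ft=\bigoplus U_i$ into reductions of irreducible rational representations of $W_X$. Accordingly, write $t=\sum t_i$ and $V_a=\bigoplus V_i$. Partition $\Sigma=\bigsqcup\Sigma_i$ so that, for $x\in\Sigma_i$, the inertia at $x$ does not fix all the values of $t_i$.

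Suppose that $\Sigma_i\neq\emptyset$. Then $t_i\neq0$, so the kernel of the action of $W_X$ on $X$ has a nonzero invariant in $U_i$, and hence acts trivially on $U_i$. The image $\Gamma_i$ of $W_X$ in $\mathrm{GL}(U_i)$ is thus the Galois group of an intermediate cover of $X\to C$. Define $V_i'\subseteq V_i$ from this cover and $\Sigma_i$, as in the previous subsection. If $\Sigma_i=\emptyset$, put $V_i'=V_i$.

By \eqref{eq:tangent}, the section $t_i$ and all the sections $\partial_\xi t_i$ lie in $H^0(V_i')$. Indeed, above $\Sigma_i$ their inertia-invariant components have integral order $>-1$, and their other components have positive order. When inertia acts by a reflection, $\beta$ is a positive element of $(\frac12+\mathbb Z)\cap p\,\mathbb Z_{(p)}$, so $\beta\geq p/2$. Proposition \ref{prop:clifford} now yields
\[
\dim Z=\dim\ker\partial+\rank\partial\leq\sum_i\bigl(|\Sigma_i|+h^0(V_i')\bigr)\leq\sum_ih^0(V_i)=h^0(V_a).\qedhere
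\]
\end{proof}

\subsection{\texorpdfstring{$\delta$}{delta}-regularity and resonance}

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $\cL$ is not resonant. Let $Z\subseteq A$ be irreducible, with geometric generic point $a$. The last term of \eqref{eq:RR} vanishes unless $\pi^*\cN$ is trivial. In that case $W_X$ acts on the line $H^0(X,\pi^*\cN^{-1})$ by a character whose order is the order of $\cN$. By Lemma \ref{lem:res}, the last term is then at most $\dim\ft^{W_X}$. In all cases, Theorem \ref{thm:dim} and \eqref{eq:dimA} give
\[
\dim Z\leq\delta^{\rm ab}(a)+\kappa\dim T=\dim A-\delta(Z).
\]

Conversely, suppose that $\cN$ has resonant order $m$. Then $g\geq2$, $\kappa=0$ and $\dim A=n$. There is a nonzero $v\in\ft$ such that $\Gamma=\{w\in W:wv\in\mu_mv\}$ satisfies $\ft^\Gamma=0$ and acts on $v$ by a character $\chi$ of order $m$. The kernel of $\chi$ is the stabilizer $W_v$ of $v$.

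Let $\pi\colon X\to C$ be the connected \'etale $\mu_m$-cover on which $\cN$ has a trivialization $\sigma$. Let $\Gamma$ act on $X$ through $\Gamma/W_v\cong\mu_m$, in such a way that $\sigma\otimes v$ is invariant. Put
\[
H=(H^0(X,\pi^*\cL)\otimes\ft)^\Gamma.
\]
The Chevalley map $H\to A$ has finite fibers. Let $Z$ be the closure of its image.

The values of every $t\in H$ are fixed by $W_v$. For $t=\eta\sigma\otimes v$, with $0\neq\eta\in H^0(C,\omega_C)$, no other element of $W$ fixes them all. The same is then true for general $t\in H$. Such a $t$ maps $X$ birationally onto a reduced component of the cameral curve of its image $a\in Z$, and $W_X=\Gamma$. Since $\pi$ is \'etale, we have $H=H^0(V_a)$. So \eqref{eq:RR} gives
\[
\dim Z=\dim H=\delta^{\rm ab}(a)+\dim\ft^\chi>\delta^{\rm ab}(a).
\]
Hence $\codim_AZ<\delta(Z)$, and $P^\circ$ is not $\delta$-regular.
\end{proof}

\begin{remark}
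The simplest resonant case is $G=\mathrm{SL}_2$ with $\cN$ of order $2$. Here $A=H^0(C,\omega_C^2)$, and the squares of $1$-forms make up a subvariety of dimension $g$. The Abelian part of $P^\circ$ at its general point is isogenous to the Prym variety of the double cover defined by $\cN$, which has dimension only $g-1$.
\end{remark}

\end{document}
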